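\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{prob}[thm]{\bf Problem}
\newtheorem{ex}[thm]{\bf Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HMbar}{\overline{\mathit{HM}}}
\newcommand{\HMto}{\check{\mathit{HM}}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}

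\begin{document}

\title{Definite intersection forms of amenable covers and the Chern--Simons--Dirac functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{2}
\maketitle

\begin{abstract}
We extend Donaldson's diagonalization theorem to amenable covering spaces. If a regular cover of a closed oriented smooth $4$-manifold has amenable deck group and negative semidefinite intersection form, then this form is pulled back equivariantly from a diagonal lattice. In particular, a definite nonsingular equivariant intersection form over the group ring of an amenable group is standard. Neither smoothness nor amenability can be omitted. As an application, we classify up to homeomorphism the smooth $4$-manifolds with solvable Baumslag--Solitar fundamental group and non-zero semidefinite equivariant form. The proof combines the energy filtration of monopole Floer homology with an estimate for theta functions with characteristics.
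\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Intersection forms of infinite covers}

A definite intersection form of a closed oriented smooth $4$-manifold $X$ is diagonalizable over $\Z$, by a theorem of Donaldson (\cite{D83}, \cite{D87}). When $X$ is not simply connected, the form that enters the classification of $X$ is the intersection form of its universal cover, regarded as a hermitian form over the group ring. Much less is known about the constraints that a smooth structure puts on this form.

\begin{defn}
An oriented $4$-manifold $Z$, possibly non-compact or with boundary, is \emph{negative semidefinite} if every class in $H_2(Z;\Z)$ has non-positive self-intersection. In this case $L(Z)$ denotes the quotient of $H_2(Z;\Z)$ by the radical of the intersection form. We give $L(Z)$ the negative of the intersection form, which is positive definite.
\end{defn}

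\begin{prob}\label{problem}
Let $\wt X$ be a negative semidefinite regular cover of a closed oriented smooth $4$-manifold. For which deck groups must $L(\wt X)$ be a sublattice of a diagonal lattice?
\end{prob}

The closest earlier result concerns $\pi_1(X)=\Z$. Friedl, Hambleton, Melvin and Teichner \cite{FHMT} showed that a certain definite form over $\Z[\Z]$ is not realized smoothly, by applying Donaldson's theorem to finite covers. They conjectured that all smoothly realized forms over $\Z[\Z]$ are extended from $\Z$. In related directions, Taubes \cite{T87} proved a diagonalization theorem for manifolds with a periodic end, and Fr\o yshov \cite{F12} and Nakamura \cite{N13} proved versions for local coefficients of rank one.

Donaldson's theorem for finite covers does not answer Problem~\ref{problem} even for the group $\Z^2$. The universal cover of $(S^2\times T^2)\#\CPbar$ is negative semidefinite, but all its finite covers are indefinite. Moreover, a deck group need not have any non-trivial finite quotient. Our main theorem solves the problem for all amenable groups. We write $\Z^{(I)}$ for the free abelian group with an orthonormal basis indexed by a set $I$.

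\begin{thm}\label{main}
Let $X$ be a closed connected oriented smooth $4$-manifold, and let $\wt X\to X$ be a connected regular cover with amenable deck group $\Gamma$. If $\wt X$ is negative semidefinite, then there are an action of $\Gamma$ on some $\Z^{(I)}$ by signed permutations and a $\Gamma$-equivariant isometric embedding
\[
L(\wt X)\longrightarrow \Z^{(I)}.
\]
\end{thm}

There is no hypothesis on $\pi_1(\wt X)$. The group $\Gamma$ may have torsion and need not be residually finite. The module $L(\wt X)$ need not be finitely generated over $\Z[\Gamma]$, and the hermitian form
\[
\lambda(x,y)=\sum_{g\in\Gamma}(gx\cdot y)\,g
\]
may be singular. In the nonsingular case we obtain the exact analog of Donaldson's theorem.

\begin{cor}\label{nonsingular}
In the situation of Theorem~\ref{main}, suppose that $L(\wt X)$ is a finitely generated projective $\Z[\Gamma]$-module on which $\lambda$ is nonsingular. Then $L(\wt X)$ is a free $\Z[\Gamma]$-module with a $\lambda$-orthonormal basis.
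\end{cor}

Both statements fail for topological $4$-manifolds, and both fail for some non-amenable groups. See Examples~\ref{top} and~\ref{DJ}.

\subsection{Smoothability and classification}

The first application is a non-smoothability theorem in which the ordinary intersection form of the manifold is allowed to be odd and indefinite.

\begin{cor}\label{sum}
Let $M$ and $V$ be closed connected oriented topological $4$-manifolds. Suppose that $M$ has a negative semidefinite connected regular cover with amenable deck group, and that the intersection form of $V$ is negative definite and not diagonalizable. Then $M\#V$ has no smooth structure.
\end{cor}

For instance, $M$ can be any aspherical manifold with amenable fundamental group, any mapping torus, or any surface bundle over $T^2$.

The second application concerns the groups $B(k)=\langle a,b\mid aba^{-1}=b^k\rangle$. Let $M_k$ be the boundary of a smooth regular neighborhood in $\R^5$ of the $2$-complex of this presentation. For example, $B(1)=\Z^2$ and we may take $M_1=S^2\times T^2$. Hambleton, Kreck and Teichner \cite{HKT} showed that every nonsingular hermitian form on a finitely generated stably free $\Z[B(k)]$-module is realized, modulo the radical, by a topological $4$-manifold. Among the definite forms, only the standard ones are realized smoothly.

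\begin{cor}\label{BS}
Let $X$ be a closed oriented smooth $4$-manifold with $\pi_1(X)\cong B(k)$. If the intersection form of its universal cover is negative semidefinite and non-zero, then $X$ is homeomorphic to $M_k\# r\CPbar$ for some $r\geq1$.
\end{cor}

\subsection{Semidefinite fillings and the defect}

For a positive definite integral lattice $A$ of finite rank, let $A^*$ be the dual lattice. A covector $c\in A^*$ is \emph{characteristic} if $c\cdot v\equiv v\cdot v \pmod 2$ for all $v\in A$. The \emph{defect} of $A$ is
\[
\delta(A)=\rank A-\min\{\,|c|^2 : c\in A^*\text{ is characteristic}\,\}.
\]
We prove Theorem~\ref{main} by comparing two estimates for the defect of large compact pieces of $\wt X$.

The upper estimate is gauge theoretic. Let $\beta=(r_0,R_0,R_1,\dots)$ be a sequence of positive numbers. A closed Riemannian manifold is \emph{$\beta$-bounded} if its injectivity radius is at least $r_0$ and $|\nabla^j\mathrm{Rm}|\le R_j$ for every $j$.

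\begin{thm}\label{filling}
There is a constant $C=C(\beta)$ with the following property. If $K$ is a compact connected negative semidefinite smooth $4$-manifold whose boundary $N$ is non-empty and carries a $\beta$-bounded metric, then
\[
\delta(L(K))\le C\vol(N).
\]
\end{thm}

Upper bounds for the defect in terms of Floer theoretic invariants of $N$ go back to Fr\o yshov \cite{F96}. For $b_1(N)>0$, Behrens and Golla \cite{BG} and Levine and Ruberman \cite{LR} used Heegaard Floer homology with fully twisted coefficients, and we follow their choice of coefficients. Lin and Lipnowski \cite{LL} bounded the Fr\o yshov invariants of hyperbolic rational homology spheres in terms of the volume, the injectivity radius and a spectral gap. We need a bound which is linear in the volume and involves no spectral gap.

To obtain it, we filter monopole Floer homology by the Chern--Simons--Dirac functional, as is done with the Chern--Simons functional in instanton theory (\cite{Da}, \cite{NST}). The grading of a monopole is a \emph{negative} multiple of the value of this functional, up to an error of order $\vol(N)$. Hence an irreducible monopole of large grading cannot flow to a reducible one. A comparison of this kind between spectral flow and the Chern--Simons functional appears in the work of Taubes \cite{T07}.

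The lower estimate (Proposition~\ref{theta}) says that $m$ mutually orthogonal sublattices of a certain type contribute at least $m/2$ to the defect. Its proof extends the modular forms argument of Elkies \cite{E95} to theta functions with characteristics. The signed sum over the shortest vectors of a coset which appears there was introduced in instanton theory by Fr\o yshov \cite{F02}.

Section~\ref{prelim} collects the facts we use about lattices, bounded geometry and monopole Floer homology. Theorem~\ref{filling} is proved in Section~\ref{upper}, and the lower estimate in Section~\ref{lower}. In Section~\ref{mainproof} we apply both along a F\o lner sequence and prove Theorem~\ref{main}. Section~\ref{apps} contains the examples and the proofs of the corollaries.

\section{Preliminaries}\label{prelim}

\subsection{The lattice of a semidefinite $4$-manifold}

By the Cauchy--Schwarz inequality, the radical of a semidefinite form consists of the classes of square zero. So if $K$ is a codimension zero submanifold of a negative semidefinite manifold $Z$, then $L(K)$ is a sublattice of $L(Z)$. For a lattice $A$ of finite rank we have $\det A=|A^*/A|$.

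\begin{lem}\label{topology}
Let $K$ be a compact negative semidefinite smooth $4$-manifold with boundary $N$.
\begin{enumerate}
\item For each characteristic covector $c$ of $L(K)$, there is a spin$^c$ structure $\s_K$ on $K$ such that $c_1(\s_K)|_N$ is torsion and $c_1(\s_K)^2=-|c|^2$.
\item $\det L(K)\le|\Tors H_1(N;\Z)|$.
\item The lattice $L(K)$ does not change if we remove a neighborhood of a properly embedded arc, or do surgery on a loop of infinite order in $H_1(K;\Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J\subset H^2(K;\Z)$ be the subgroup of classes vanishing on the radical. These are the classes which rationally come from $H^2(K,N)\cong H_2(K)$, or equivalently whose restriction to $N$ is torsion. The evaluation map $H^2(K;\Z)\to\operatorname{Hom}(H_2(K;\Z),\Z)$ is onto. Since $K$ is spin$^c$, every characteristic element of the target is therefore the image of a first Chern class. This gives (1). The group $J/\operatorname{im}H_2(K;\Z)$ injects into $\Tors H_1(N;\Z)$ and surjects onto $L(K)^*/L(K)$, which gives (2).

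For (3), let $K^\circ$ be the complement of the arc or loop. The map $H_2(K^\circ)\to H_2(K)$ is onto by general position. If $K'$ is the result of the surgery, then $H_2(K^\circ)\to H_2(K')$ is onto because the attaching circle has infinite order. A surjection that preserves intersection numbers induces an isometry modulo radicals.
\end{proof}

\subsection{Three-manifolds of bounded geometry}

Until the end of Section~\ref{upper}, the letter $C$ and the constants implicit in $O(\cdot)$ depend only on $\beta$. The volume of a $\beta$-bounded manifold is bounded below, so additive constants can be absorbed in $O(\vol N)$.

The following estimates are known. The bound for the $\eta$-invariant is due to Cheeger and Gromov \cite{CG}, and to Ramachandran \cite{R93} for general Dirac operators.

\begin{lem}\label{geometry}
Let $N$ be a closed oriented $\beta$-bounded $3$-manifold.
\begin{enumerate}
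\item $b_1(N)+\log|\Tors H_1(N;\Z)|\le C\vol(N)$.
\item Let $D$ be the odd signature operator, or the Dirac operator of a spin$^c$ connection whose curvature has all covariant derivatives bounded in terms of $\beta$. Then $|\eta(D)|\le C\vol(N)$, and $D$ has at most $Ce^{R^2}\vol(N)$ eigenvalues in $[-R,R]$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $N$ by convex balls of a fixed radius, centered at a maximal separated set. The nerve is homotopy equivalent to $N$ and has $O(\vol N)$ simplices. The order of $\Tors H_1$ divides any non-zero minor of maximal size of the second boundary matrix. The columns of this matrix have length $\sqrt3$, so (1) follows from Hadamard's inequality.

The Weitzenb\"ock formula and Kato's inequality give $\Tr e^{-D^2}\le C\vol(N)$, which bounds the number of eigenvalues. In the formula
\[
\eta(D)=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\Tr\bigl(De^{-tD^2}\bigr)\,dt,
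\]
the part $t\ge1$ is at most $\Tr e^{-D^2}$ in absolute value. For $t\le1$, the pointwise trace of the kernel of $De^{-tD^2}$ is $O(t^{1/2})$ by the cancellation theorem of Bismut and Freed \cite{BF}. The constant is uniform, since the remainder in the local heat expansion is controlled by the local geometry.
\end{proof}

\subsection{Monopole Floer homology with local coefficients}\label{HM}

We use the conventions of Kronheimer and Mrowka \cite{KM}, over $\F=\Z/2$. Let $N$ be a closed connected oriented Riemannian $3$-manifold and $\s$ a torsion spin$^c$ structure. Fix a spin$^c$ connection $B_0$ whose determinant connection $B_0^t$ is flat. The Chern--Simons--Dirac functional
\[
\cL(B,\Psi)=-\frac18\int_N (B^t-B_0^t)\wedge F_{B^t}+\frac12\int_N\langle D_B\Psi,\Psi\rangle
\]
is gauge invariant. We write $\cL_\fq$ for the functional with an admissible perturbation $\fq$, normalized to vanish at $(B_0,0)$.

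Dividing by only the identity component of the gauge group gives a cover of the blown-up configuration space, with deck group $H^1(N;\Z)$. Let $\cR$ be the local system whose stalks are the $\F$-vector spaces spanned by the fibers of this cover. All Floer groups of $N$ below have coefficients in $\cR$. We need the following facts from \cite[Sections 22, 23, 25 and 28.3]{KM}.

\begin{itemize}
\item[(i)] Let $C^o$, $C^s$ and $C^u$ be generated by the irreducible, boundary-stable and boundary-unstable critical points. The groups $\HMbar(N,\s)$ and $\HMto(N,\s)$ are the homologies of $\bar C=C^s\oplus C^u$ and $\check C=C^o\oplus C^s$. The differentials and the chain map $i\colon\bar C\to\check C$ are
\[
\bar\partial=\begin{pmatrix}\bar\partial^s_s&\bar\partial^u_s\\ \bar\partial^s_u&\bar\partial^u_u\end{pmatrix},\qquad
\check\partial=\begin{pmatrix}\partial^o_o&\partial^u_o\bar\partial^s_u\\ \partial^o_s&\bar\partial^s_s+\partial^u_s\bar\partial^s_u\end{pmatrix},\qquad
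i=\begin{pmatrix}0&\partial^u_o\\ 1&\partial^u_s\end{pmatrix}.
\]
Each of the maps $\partial^*_*$ and $\bar\partial^*_*$ counts downward gradient trajectories of $\cL_\fq$.

\item[(ii)] Let $W$ be a cobordism from $S^3$ to $N$ with a spin$^c$ structure $\s_W$ extending $\s$. Put
\[
d(W)=\frac{c_1(\s_W)^2-\sigma(W)}4-\frac{\chi(W)+\sigma(W)+b_1(N)}2.
\]
The rational grading of a critical point $\fa$ is $\gr\fa=d(W)-\dim(W,\fa)$. Here $\dim(W,\fa)$ is the formal dimension of the moduli space on $W$ from the lowest boundary-stable critical point of $S^3$ to $\fa$. In $\bar C$, the gradings of boundary-unstable points are lowered by one.

\item[(iii)] Suppose also that $b_1(W)=0$. Then the gauge group of $W$ is connected, so restriction to $N$ lifts to the cover defining $\cR$. This gives a $W$-morphism from the trivial local system to $\cR$. It induces maps $\HMbar(W,\s_W)$ and $\HMto(W,\s_W)$ of degree $d(W)$, which commute with $i_*$.

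\item[(iv)] We have $\HMbar_{-2}(S^3)=\F$ and $\HMto_{-2}(S^3)=0$.
\end{itemize}

The next lemma is the monopole counterpart of a result in \cite{BG}. When $b_1(N)=0$, it is contained in \cite[Proposition 39.1.2]{KM}.

\begin{lem}\label{bar}
If $b_1(W)=b^+(W)=0$, then $\HMbar(W,\s_W)$ is non-zero on $\HMbar_{-2}(S^3)$.
\end{lem}

\begin{proof}
The statement does not depend on the perturbation, so we use the one in \cite[Section 35.1]{KM}. Let $\mathbb T$ be the torus of flat spin$^c$ connections on $N$. Choose a small Morse--Smale function $f$ on $\mathbb T$ with a single local minimum $\alpha_0$. Perturb $\cL$ by the pull-back of $f$ under the harmonic projection, and then by a small term vanishing on the reducibles, so that the perturbation becomes admissible.

The reducible critical points are the pairs $(\alpha,k)$, where $\alpha$ is a critical point of $f$ and $k\in\Z$ labels an eigenvalue of the perturbed Dirac operator. Reducible trajectories lie over gradient lines of $f$, so $\bar C$ is filtered by the Morse index of $\alpha$. The part of $\bar\partial$ which preserves this index vanishes for reasons of parity. The part which lowers it by one is the Morse differential of $f$, in each degree of the tower (\cite[Sections 33--34]{KM}). With coefficients in $\cR$, the Morse complex computes the homology of the universal cover of $\mathbb T$. This is $\F$, generated by any lift of $\alpha_0$. Thus the spectral sequence collapses, and every lift of every $(\alpha_0,k)$ represents a non-zero class in $\HMbar(N,\s)$.

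Attach cylindrical ends to $W$ and consider the equation for the connection in a reducible solution. Since $b_1(W)=b^+(W)=0$, the unperturbed equation has exactly one solution of finite energy up to gauge. This solution is regular when its limit is allowed to vary in $\mathbb T$. On the end, the perturbed equation splits into the unperturbed linear equation for the coexact part and the gradient flow of $f$ for the harmonic part. So solutions of finite energy correspond to solutions on a fixed compact manifold with a fixed spectral boundary condition. By the implicit function theorem, there is still exactly one solution $A$ when the perturbations are small.

The space of solutions with limit $\alpha$ has formal dimension $-\operatorname{ind}_f(\alpha)$. Hence $A$ converges to $\alpha_0$ for a regular perturbation. As in the proof of \cite[Proposition 39.1.2]{KM}, the zero-dimensional reducible moduli space over $A$ which starts at a given generator for $S^3$ is a single point. It is the projectivization of the one-dimensional kernel of a weighted Dirac operator. The image of that generator is therefore a lift of some $(\alpha_0,k)$.
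\end{proof}

\section{An upper bound for the defect}\label{upper}

\subsection{Gradings and the Chern--Simons--Dirac functional}

In this subsection $N$ is connected and $\beta$-bounded, and $\s$ is torsion.

\begin{prop}\label{grading}
The following hold for every sufficiently small admissible perturbation $\fq$.
\begin{enumerate}
\item Every irreducible critical point $\fa$ satisfies
\[
\Bigl|\gr\fa+\frac{\cL_\fq(\fa)}{2\pi^2}\Bigr|\le C\vol(N).
\]
\item Every reducible critical point $\fa$ satisfies $|\cL_\fq(\fa)|\le1$. If $\fa$ is boundary-unstable, then $\gr\fa\le C\vol(N)$.
\end{enumerate}
The required smallness of $\fq$ may depend on $(N,\s)$, but $C$ depends only on $\beta$.
\end{prop}

\begin{proof}
Let $(B,\Psi)$ be a critical point of the unperturbed functional. The Weitzenb\"ock formula and the maximum principle give $|\Psi|\le C$, and hence $|F_{B^t}|\le C$. Elliptic regularity, in Coulomb gauge on balls of a fixed radius, bounds all derivatives of $F_{B^t}$ in terms of $\beta$. So Lemma~\ref{geometry}(2) applies to $D_B$.

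Take $(W,\s_W)$ as in (ii) of Section~\ref{HM}, with a product metric near the boundary. Let $A$ be a spin$^c$ connection on $W$ which is the spin connection near $S^3$ and is pulled back from $B$ near $N$. Let $\mu(B)$ be the real index of $D_A^+\oplus(d^*+d^+)$ with Atiyah--Patodi--Singer boundary conditions. We apply the index theorem of \cite{APS} to these operators, and eliminate the Pontryagin form by the signature formula. This gives
\[
\mu(B)=\frac14\Bigl(\int_Wc_1(A)^2-\sigma(W)\Bigr)-\frac{\chi(W)+\sigma(W)}2+O(\vol N).
\]
The error is a fixed linear combination of $1$, $b_1(N)$, $\dim\ker D_B$ and two $\eta$-invariants, and Lemma~\ref{geometry} bounds all of these.

Put $b=B^t-B_0^t$. Since $c_1(A)=\frac i{2\pi}F_{A^t}$ and $D_B\Psi=0$, Stokes' theorem gives
\[
\int_Wc_1(A)^2-c_1(\s_W)^2=-\frac1{4\pi^2}\int_Nb\wedge db=\frac2{\pi^2}\cL(B,\Psi).
\]
(The sign agrees with the fact that an anti-self-dual connection on a cylinder has $\int c_1^2\le0$ and decreases $\cL$.) Therefore
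\begin{equation}\label{index}
d(W)-\mu(B)=-\frac{\cL(B,\Psi)}{2\pi^2}+O(\vol N).
\end{equation}

Now let $\fa$ be a critical point for $\fq$. By compactness, if $\fq$ is small then the configuration underlying $\fa$ is close, up to gauge, to an unperturbed critical point $(B,\Psi)$. We can take the latter to be reducible if $\fa$ is. In particular, we may assume $|\cL_\fq(\fa)-\cL(B,\Psi)|\le1$. Since $\cL$ vanishes at unperturbed reducibles, this proves the first claim in (2).

The extended Hessian of $\cL_\fq$ at the configuration underlying $\fa$ has the form $(D_B\oplus S)+h$. Here $S$ is the odd signature operator, and $h$ is symmetric with $L^2$ operator norm at most $C$. Indeed, $h$ is the sum of an algebraic term linear in $\Psi$ and terms that tend to zero with $\fq$. Along the path $(D_B\oplus S)+th$, $0\le t\le1$, only eigenvalues starting in $[-C,C]$ can reach zero. By Lemma~\ref{geometry}(2), the spectral flow is $O(\vol N)$.

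Suppose that $\fa$ is irreducible, or is a reducible critical point given by the negative Dirac eigenvalue closest to zero. Up to a universally bounded term, $\dim(W,\fa)$ is then the index on $W$ with the spectral boundary condition defined by this Hessian. Hence $\dim(W,\fa)=\mu(B)+O(\vol N)$. By \eqref{index}, we obtain (1), and we obtain (2) for these reducible points. The other boundary-unstable points over the same connection have smaller gradings.
\end{proof}

\begin{cor}\label{injective}
The map $i_*\colon\HMbar_j(N,\s)\to\HMto_j(N,\s)$ is injective for all $j>C\vol(N)$.
\end{cor}

\begin{proof}
If there is a trajectory from an irreducible critical point $\fa$ to a reducible one, then $\cL_\fq(\fa)\ge-1$. By Proposition~\ref{grading}(1), this forces $\gr\fa\le C\vol(N)$. So after enlarging $C$, we have $\partial^o_s=0$ on $C^o_{j+1}$. By Proposition~\ref{grading}(2), we may also assume that $C^u$ vanishes in degrees at least $j-1$.

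Let $\xi\in\bar C_j=C^s_j$ be a cycle with $i\xi=\check\partial(\zeta^o,\zeta^s)$. The $C^s$ component of this equation reads $\xi=\bar\partial^s_s\zeta^s=\bar\partial\zeta^s$. Thus $\xi$ is a boundary in $\bar C$.
\end{proof}

\subsection{Proof of Theorem~\ref{filling}}

Let $N_1,\dots,N_l$ be the components of $N$. Remove neighborhoods of disjoint arcs joining $N_i$ to $N_{i+1}$, so that the boundary becomes $N_1\#\cdots\#N_l$. We form this connected sum with necks of a fixed size, at most two on each summand. The resulting metric is $\beta'$-bounded for some $\beta'$ depending only on $\beta$, and its volume is at most $C\vol(N)$. Next do surgery on loops to make the first Betti number of the $4$-manifold zero. By Lemma~\ref{topology}(3), we have reduced to the case where $N$ is connected and $b_1(K)=0$.

Let $c$ be a shortest characteristic covector of $L(K)$, and let $\s_K$ be given by Lemma~\ref{topology}(1). Remove a ball from $K$ to obtain a cobordism $(W,\s_W)$ from $S^3$ to $N$. The radical of $H_2(K)$ has rank $b_1(N)$. Hence $\sigma(W)=-\rank L(K)$ and $\chi(W)+\sigma(W)=b_1(N)$, and so
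\[
d(W)=\tfrac14\delta(L(K))-b_1(N).
\]
Let $\xi$ be the image under $\HMbar(W,\s_W)$ of the generator of $\HMbar_{-2}(S^3)$. It is non-zero by Lemma~\ref{bar}, and $i_*\xi=0$ by (iii) and (iv) of Section~\ref{HM}. Corollary~\ref{injective} shows that its degree $d(W)-2$ is at most $C\vol(N)$. Since $b_1(N)\le C\vol(N)$, the theorem follows. \qed

\section{A lower bound for the defect}\label{lower}

In this section, lattices are positive definite, integral and of finite rank.

\begin{defn}
A vector $w$ of a lattice $B$ is \emph{isolated in $B$} if $|w|^2\ge2$ and the only covectors $y\in B^*$ with $|y|^2\le y\cdot w$ are $0$ and $w$.
\end{defn}

For example, a shortest vector of a unimodular lattice without unit vectors is isolated.

\begin{prop}\label{theta}
Suppose that a lattice $A$ contains mutually orthogonal sublattices $B_1,\dots,B_m$, and that each $B_i$ contains a vector $w_i$ which is isolated in $B_i$. Then $\delta(A)\ge m/2$.
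\end{prop}

\begin{proof}
\emph{Step 1: a unimodular overlattice.} We use a variant of a construction of Owens and Strle \cite{OS}. Write $\det A-1$ as a sum of four squares. Multiplication by the corresponding quaternion is an integral $4\times4$ matrix $Q$ with $Q^TQ=(\det A-1)I$. Set
\[
U=\{(x,y)\in(A^*)^4\oplus(A^*)^4 : y-Qx\in A^4\}.
\]
Modulo $\Z$, we have $(x,y)\cdot(x',y')\equiv(\det A)\,x\cdot x'\equiv0$. So $U$ is integral. It contains $A^8$ with index $(\det A)^4$, so it is unimodular. Each of the eight components of a characteristic vector of $U$ is a characteristic covector of $A$. Hence $\delta(U)\le8\delta(A)$, and it suffices to prove $\delta(U)\ge4m$.

Regard the $B_i$ as sublattices of the first copy of $A$, and put $w=\sum w_i$. For $u\in U$, the orthogonal projection $y_i$ of $u$ to $B_i\otimes\R$ lies in $B_i^*$. Therefore
\begin{equation}\label{short}
\Bigl|u-\frac w2\Bigr|^2-\frac{|w|^2}4=|u|^2-u\cdot w\ \ge\ \sum_i\bigl(|y_i|^2-y_i\cdot w_i\bigr)\ \ge\ 0 .
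\end{equation}
The left side vanishes exactly when $u$ is the sum of a subset of the $w_i$.

\emph{Step 2: a theta function.} Let $n=\rank U$. For $\tau$ in the upper half plane, put $q=e^{\pi i\tau}$. For $a,b\in U$ and $z\in U\otimes\mathbb C$, define
\[
\theta_{a,b}(\tau,z)=\sum_{v\in U+a/2}\exp\bigl(\pi i\tau|v|^2+2\pi i\,v\cdot(z+b/2)\bigr).
\]
Write $\doteq$ for equality up to a constant factor of modulus one. Up to such a factor, $\theta_{a,b}$ depends only on $a$ and $b$ modulo $2U$. Let $c\in U$ be characteristic. Direct substitution and Poisson summation give
\begin{align}
\theta_{a,b}(\tau+1,z)&\doteq\theta_{a,\,a+b+c}(\tau,z),\label{T}\\
\theta_{a,b}(-1/\tau,z/\tau)&\doteq(\tau/i)^{n/2}e^{\pi i\,z\cdot z/\tau}\,\theta_{b,a}(\tau,z).\label{S}
\end{align}

By \eqref{short}, the term of lowest order in $q$ of $\theta_{w,w}$ is a constant multiple of
\[
q^{|w|^2/4}\prod_{i=1}^m\bigl(e^{-\pi i\,w_i\cdot z}+(-1)^{|w_i|^2}e^{\pi i\,w_i\cdot z}\bigr).
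\]
The order of vanishing of this product at $z=0$ is the number of $i$ for which $|w_i|^2$ is odd. Let $j$ be the least degree in which the Taylor series of $\theta_{w,w}$ in $z$ is not identically zero in $\tau$. Then $j$ is at most that number. Since each $|w_i|^2\ge2$, we obtain
\begin{equation}\label{gain}
|w|^2-j\ge2m.
\end{equation}

Choose $z_0$ such that $f(\tau)=\partial_s^j\,\theta_{w,w}(\tau,sz_0)|_{s=0}$ is not identically zero. As the lower derivatives vanish, the exponential factor in \eqref{S} does not affect this derivative. So \eqref{T} and \eqref{S} give
\[
|f(\tau+2)|=|f(\tau)|,\qquad |f(-1/\tau)|=|\tau|^{n/2+j}|f(\tau)|.
\]
They also express $\theta_{w,w}(1-1/\tau,z/\tau)$ in terms of $\theta_{c,w}(\tau,z)$, which is a sum over halves of characteristic vectors. Hence, as $\operatorname{Im}\tau\to\infty$,
\[
f(\tau)=O\bigl(|q|^{|w|^2/4}\bigr),\qquad |\tau|^{-n/2-j}f(1-1/\tau)=O\bigl(|q|^{(n-\delta(U))/4}\bigr).
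\]

\emph{Step 3: the maximum principle.} Let $G$ be the group generated by $\tau\mapsto\tau+2$ and $\tau\mapsto-1/\tau$. Its quotient has two cusps, represented by $\infty$ and $1$. Let $\vartheta=\sum_{k\in\Z}q^{k^2}$, and let $\psi=q^{1/4}\prod_{k\geq1}(1-q^{2k})^3$ be the cube of the Dedekind function. Neither has a zero in the upper half plane. Their absolute values transform under $G$ with weights $1/2$ and $3/2$. As $\operatorname{Im}\tau\to\infty$,
\[
|\vartheta(1-1/\tau)|\sim2|\tau|^{1/2}|q|^{1/4},\qquad|\psi(1-1/\tau)|\sim|\tau|^{3/2}|q|^{1/4}.
\]
For real $\gamma$, the function
\[
H_\gamma=|f|\;|\vartheta|^{\,j-n+12\gamma}\;|\psi|^{-j-4\gamma}
\]
is therefore $G$-invariant, and it is the modulus of a non-zero holomorphic function. At the two cusps,
\[
H_\gamma(\tau)=O\bigl(|q|^{(|w|^2-j)/4-\gamma}\bigr),\qquad H_\gamma(1-1/\tau)=O\bigl(|q|^{2\gamma-\delta(U)/4}\bigr).
\]
If $\delta(U)/8<\gamma<(|w|^2-j)/4$ for some $\gamma$, then $H_\gamma$ tends to zero at both cusps. It then attains a positive maximum and is not constant, which is impossible. Thus $\delta(U)\ge2(|w|^2-j)\ge4m$ by \eqref{gain}.
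\end{proof}

\section{F\o lner sequences and proof of the main theorem}\label{mainproof}

Let $X$, $\wt X$ and $\Gamma$ be as in Theorem~\ref{main}. Put $L=L(\wt X)$, and let $\mathcal H$ be the Hilbert space completion of $L\otimes\R$. The target of our embedding is the following $\Gamma$-invariant subgroup of $\mathcal H$, which contains $L$.

\begin{defn}
We set $L^\#=\{x\in\mathcal H : x\cdot v\in\Z\text{ for all }v\in L\}$.
\end{defn}

\begin{thm}[Theorem~\ref{main}]\label{precise}
The group $L^\#$ has an orthonormal $\Z$-basis.
\end{thm}

This implies Theorem~\ref{main}, because $\Gamma$ permutes the unit vectors of $L^\#$. If $\Gamma$ is finite, then $L^\#=L$ and the statement is Donaldson's theorem \cite{D87} for $\wt X$. For the rest of this section we assume that $\Gamma$ is infinite.

Two compact cycles in $\wt X$ are disjoint after translating one of them by any $g$ outside a finite set. Since $L\otimes\R$ is dense in $\mathcal H$, it follows that
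\begin{equation}\label{decay}
gx\cdot y\to0\quad\text{as }g\to\infty\text{ in }\Gamma,\qquad\text{for all }x,y\in\mathcal H.
\end{equation}

\subsection{Compact pieces with small boundary}

By amenability, there are non-empty finite sets $F_n\subset\Gamma$ such that $|F_nh\,\triangle\,F_n|=o(|F_n|)$ for each $h\in\Gamma$.

\begin{prop}\label{folner}
There are finitely generated sublattices $L_n\subset L$ with the following properties.
\begin{enumerate}
\item $\limsup_n\delta(L_n)/|F_n|\le0$.
\item $\log\det L_n=o(|F_n|)$.
\item Let $A\subset L$ be a finitely generated sublattice and $E\subset\Gamma$ a finite set. Then there are $\kappa>0$ and, for all large $n$, finite sets $S_n\subset\Gamma$ with $|S_n|\ge\kappa|F_n|$, such that $gA\subset L_n$ for all $g\in S_n$ and $g^{-1}h\notin E$ for all distinct $g,h\in S_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Lift a Riemannian metric from $X$. Choose a smooth compactly supported function $\varphi\ge0$ on $\wt X$ with $\sum_{g\in\Gamma}g\varphi=1$, and put $f_n=\sum_{g\in F_n}g\varphi$. For a compact set $Z\subset\wt X$, let $E_Z$ be the finite set of $h$ such that the support of $h\varphi$ meets $Z$.

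Choose a compact set $Z_0$ whose translates cover $\wt X$, and let $Z_1$ be a compact neighborhood of $Z_0$. On $Z_1$, each translate of each $f_n$ agrees with one of the finitely many functions $\sum_{h\in J}h\varphi$, where $J\subset E_{Z_1}$. Let $s\in(0,1)$ be a regular value of all these functions. Then
\[
K_n=\{f_n\ge s\}
\]
is a compact smooth submanifold. Near each of its points, the boundary $N_n$ is a translate of one of finitely many fixed hypersurfaces. So the $N_n$ are $\beta$-bounded for a single $\beta$.

If $N_n$ meets $gZ_0$, then $gE_{Z_0}$ meets both $F_n$ and its complement. The number of such $g$ is $o(|F_n|)$, and hence $\vol(N_n)=o(|F_n|)$.

Set $L_n=L(K_n)$. Every component of $K_n$ has non-empty boundary, as $\wt X$ is connected and non-compact. The defect is additive under orthogonal sums, so Theorem~\ref{filling} gives (1). Lemmas~\ref{topology}(2) and~\ref{geometry}(1) give (2).

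For (3), choose a compact set $Z$ containing cycles that generate $A$. All but $o(|F_n|)$ elements $g\in F_n$ satisfy $gE_Z\subset F_n$. For these, $f_n=1$ on $gZ$, so $gA\subset L_n$. A maximal subset of these elements with the required separation contains at least a fraction $1/(2|E|+1)$ of them.
\end{proof}

\subsection{Integrality of $L^\#$}

We write $\|T\|_1$ for the sum of the singular values of a matrix $T$. For vectors $a_g,b_h\in\mathcal H$ indexed by a finite set,
\begin{equation}\label{trace}
\bigl\|(a_g\cdot b_h)_{g,h}\bigr\|_1\le\Bigl(\sum|a_g|^2\Bigr)^{1/2}\Bigl(\sum|b_h|^2\Bigr)^{1/2}.
\end{equation}
The next lemma plays the same role as the integrality of determinants in L\"uck's approximation theorem \cite{L94}.

\begin{lem}\label{matrix}
Let $A$ be a positive definite integral lattice of finite rank, and let $a_1,\dots,a_m$ and $b_1,\dots,b_m$ be elements of $A^*$. Suppose that $T$ is a real $m\times m$ matrix of rank $r\ge1$ with $T_{gh}\equiv a_g\cdot b_h \pmod\Z$. Then
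\[
\det A\ge\bigl(r/\|T\|_1\bigr)^r.
\]
\end{lem}

\begin{proof}
Choose an invertible $r\times r$ submatrix $T'$. Modulo $\Z^r$, its columns lie in the image of a homomorphism $A^*/A\to(\R/\Z)^r$. Together with $\Z^r$, they therefore generate a lattice of covolume at least $1/\det A$. So $|\det T'|\ge1/\det A$. On the other hand, $|\det T'|$ is at most the product of the $r$ non-zero singular values of $T$, which is at most $(\|T\|_1/r)^r$.
\end{proof}

Let $P_n$ be the orthogonal projection of $\mathcal H$ onto $L_n\otimes\R$. It maps $L^\#$ into $L_n^*$.

\begin{prop}\label{integral}
We have $x\cdot y\in\Z$ for all $x,y\in L^\#$.
\end{prop}

\begin{proof}
Suppose that $x\cdot y=b+\gamma$ with $b\in\Z$ and $0<|\gamma|\le1/2$. Choose $\varepsilon>0$ such that
\[
\varepsilon^2+\varepsilon|x|+\varepsilon|y|\le|\gamma|/10.
\]
Choose a finitely generated sublattice $A\subset L$ such that the projections $x',y'$ of $x,y$ to $A\otimes\R$ satisfy $|x-x'|,|y-y'|\le\varepsilon$. Let $E$ be a finite set such that $A\perp gA$ for $g\notin E$. Take $S_n$ from Proposition~\ref{folner}(3), and put $m=|S_n|$. Consider the matrix
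\[
T=(P_ngx\cdot P_nhy)_{g,h\in S_n}-bI.
\]

For $g\in S_n$ we have $P_ngx'=gx'$, so $|P_ngx-gx'|\le\varepsilon$. The same holds for $y$. The matrix $(gx'\cdot hy')_{g,h}$ equals $(x'\cdot y')I$, and $|x'\cdot y'-x\cdot y|\le\varepsilon^2$. By \eqref{trace}, it follows that
\[
T=\gamma I+R,\qquad\|R\|_1\le|\gamma|m/10.
\]
On $\ker T$, the matrix $R$ acts as $-\gamma$. So $\dim\ker T\le m/10$, and the rank $r$ of $T$ is at least $9m/10$. Also $\|T\|_1\le11m/20$. Lemma~\ref{matrix} now gives
\[
\det L_n\ge(3/2)^{9m/10}.
\]
Since $m\ge\kappa|F_n|$, this contradicts Proposition~\ref{folner}(2).
\end{proof}

\subsection{Proof of Theorem~\ref{precise}}

Let $\pm e_i$, $i\in I$, be the unit vectors of $L^\#$. By Proposition~\ref{integral}, the $e_i$ are orthonormal. For $x\in L^\#$, only finitely many of the integers $x\cdot e_i$ are non-zero, by Bessel's inequality. So there is an orthogonal decomposition
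\[
L^\#=\Z^{(I)}\oplus\Lambda,
\]
where $\Lambda$ has no unit vectors. We suppose that $\Lambda\ne0$ and derive a contradiction. Let $w\in\Lambda$ be a non-zero vector for which the integer $a=|w|^2\ge2$ is minimal.

Exhaust $L$ by finitely generated sublattices $A_1\subset A_2\subset\cdots$. We claim that $w$ is isolated in $A_k+\Z w$ for all large $k$. Let $y$ be a covector of this lattice with $|y|^2\le y\cdot w$. The Cauchy--Schwarz inequality gives $0\le y\cdot w\le a$, and the extreme values occur only for $y=0$ and $y=w$. So if the claim fails, then for infinitely many $k$ there is $y_k\in(A_k+\Z w)^*$ with
\[
y_k\cdot w\ge1,\qquad|y_k|^2\le a-1.
\]
A subsequence converges weakly to some $y\in\mathcal H$. For each $v\in L$, the number $y\cdot v$ is a limit of integers, so $y\in L^\#$. We also have $y\cdot w\ge1$ and $|y|^2\le a-1$. The component of $y$ in $\Lambda$ is then non-zero and shorter than $w$. This contradiction proves the claim.

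Fix $A=A_k$ with $k$ so large that $w$ is isolated in $B=A+\Z w$, and that the squared distance from $w$ to $A\otimes\R$ is at most $1/12$. By \eqref{decay} and Proposition~\ref{integral}, there is a finite set $E$ such that $B\perp gB$ for $g\notin E$. Take $S_n$ from Proposition~\ref{folner}(3), put $m=|S_n|$, and set
\[
L_n'=L_n+\sum_{g\in S_n}\Z\,gw\ \subset L^\#.
\]
This is a positive definite integral lattice of finite rank. It contains the $m$ mutually orthogonal sublattices $gB$, so $\delta(L_n')\ge m/2$ by Proposition~\ref{theta}. The projection $P_n$ sends characteristic covectors of $L_n'$ to characteristic covectors of $L_n$, and it does not increase lengths. Hence
\begin{equation}\label{last}
\delta(L_n)\ge\frac m2-r,\qquad\text{where } r=\rank L_n'-\rank L_n.
\end{equation}

The number $r$ is the rank of the Gram matrix $T$ of the vectors $(1-P_n)gw$, $g\in S_n$. Its entries are
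\[
T_{gh}=gw\cdot hw-P_ngw\cdot P_nhw\equiv(-P_ngw)\cdot P_nhw\pmod\Z.
\]
Since $gA\subset L_n$, we have $\|T\|_1=\Tr T\le m/12$. If $r\ge m/4$, then Lemma~\ref{matrix} gives $\det L_n\ge3^{m/4}$. By Proposition~\ref{folner}(2), this is impossible for large $n$. So $r<m/4$, and \eqref{last} gives
\[
\delta(L_n)\ge m/4\ge\kappa|F_n|/4
\]
for all large $n$. This contradicts Proposition~\ref{folner}(1). Therefore $\Lambda=0$. \qed

\section{Examples and applications}\label{apps}

\subsection{Necessity of the hypotheses}

\begin{ex}\label{top}
Let $V$ be Freedman's simply connected closed topological $4$-manifold with intersection form $-E_8\oplus-E_8$ (\cite{Fr82}). Then $T^4\#V$ has vanishing Kirby--Siebenmann invariant and fundamental group $\Z^4$. The lattice of its universal cover is an orthogonal sum of copies of $E_8$, which does not embed in a diagonal lattice. So Theorem~\ref{main} needs a smooth structure.
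\end{ex}

\begin{ex}\label{DJ}
Davis and Januszkiewicz \cite[Section 5a]{DJ} constructed a closed oriented aspherical polyhedral homology $4$-manifold with exactly one non-manifold point, whose link is the Poincar\'e sphere. Replace the cone neighborhood of this point by the $E_8$ plumbing. The result is a closed smooth $4$-manifold $X$ with the same fundamental group $\pi$. Its universal cover is obtained from a contractible space by replacing one free orbit of cones with plumbings. Hence, for one orientation of $X$, this cover is negative semidefinite with lattice $E_8\otimes\Z[\pi]$. So amenability cannot be removed from Theorem~\ref{main} or from Corollary~\ref{nonsingular}.
\end{ex}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{nonsingular}]
Let $x\in L^\#$. For $v\in L$, almost all of the integers $gx\cdot v$ vanish, by \eqref{decay}. So $v\mapsto\sum_g(gx\cdot v)g$ is a $\Z[\Gamma]$-linear map $L\to\Z[\Gamma]$. By nonsingularity, it equals $\lambda(x',\cdot)$ for some $x'\in L$. Comparing coefficients of the identity gives $x=x'$. Thus $L=L^\#=\Z^{(I)}$ by Theorem~\ref{precise}.

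The stabilizer $G$ of a pair $\{\pm e_i\}$ is finite, again by \eqref{decay}. The subgroup $\Z e_i$ is a direct summand of $L$ over $\Z[G]$, so it is projective over $\Z[G]$. A group of prime order has no projective module of $\Z$-rank one, so $G$ is trivial. One representative from each orbit of pairs $\{\pm e_i\}$ now gives a $\lambda$-orthonormal basis over $\Z[\Gamma]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sum}]
Let $\wt M$ be the given cover, with deck group $\Gamma$. Attaching a copy of $V$ at each point of an orbit gives a $\Gamma$-cover of $M\#V$, which is negative semidefinite. If $M\#V$ were smooth, Theorem~\ref{main} would embed $L(V)$ in some $\Z^n$. Since $L(V)$ is unimodular, it would be an orthogonal summand. Every unit vector lies in one of the two summands, so $L(V)$ would be diagonal.
\end{proof}

For the last corollary we use the following results of Hambleton, Kreck and Teichner.

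\begin{thm}[{\cite[Theorems A and B, Corollary 3.2]{HKT}}]\label{HKTthm}
Let $X$ be a closed oriented topological $4$-manifold with fundamental group $\pi=B(k)$.
\begin{enumerate}
\item The radical of the equivariant intersection form on $\pi_2(X)$ is isomorphic to $H^2(\pi;\Z[\pi])$. The quotient by the radical is finitely generated and stably free, and the induced form on it is nonsingular.
\item If the universal cover is not spin, then $X$ is determined up to homeomorphism, among such manifolds, by its equivariant intersection form and its Kirby--Siebenmann invariant.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Corollary~\ref{BS}]
The group $\pi=B(k)$ is solvable, and hence amenable. By Theorem~\ref{HKTthm}(1) and Corollary~\ref{nonsingular}, the equivariant intersection form of $X$ is the orthogonal sum of the zero form on $H^2(\pi;\Z[\pi])$ and $r$ copies of $\langle-1\rangle$. Since the form is non-zero, $r\ge1$.

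The presentation complex of $B(k)$ is aspherical, so the universal cover of $M_k$ is the boundary of a contractible $5$-manifold. Its intersection form therefore vanishes. By Theorem~\ref{HKTthm}(1), the equivariant intersection form of $M_k\#r\CPbar$ is then isometric to that of $X$. Both universal covers contain a class of square $-1$, so neither is spin. Both manifolds are smooth, so their Kirby--Siebenmann invariants vanish. Theorem~\ref{HKTthm}(2) gives the required homeomorphism.
\end{proof}

\end{document}
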